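\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\sym}{\operatorname{sym}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\PGL}{\operatorname{PGL}}
\newcommand{\PSL}{\operatorname{PSL}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\OO}{\mathbb{Z}[i]}
\newcommand{\Wh}{\mathcal{W}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Joint cubic moments on the Picard manifold]{Joint cubic moments of Hecke--Maass cusp forms on the Picard manifold}
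\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\mathbb X=\PSL(2,\OO)\backslash\mathbb H^3$ and let $\psi$ be a smooth compactly supported function on $\mathbb X$, or a constant. We prove unconditionally that an $L^2$-normalized Hecke--Maass cusp form $f$ with spectral parameter $t$ satisfies $\int_{\mathbb X}\psi f^3\ll t^{-\delta}$ for an absolute $\delta>0$. This is the cubic case of the Gaussian moments conjecture for this three-dimensional space. More generally, for any three such forms with $t_1\ge t_2\ge t_3$ we prove $\int_{\mathbb X}\psi f_1f_2f_3\ll t_2^{\eps}t_3^{-\delta}$. As a consequence we pass the Burgess exponent $3/16$ for triple product $L$-functions over $\mathbb Q(i)$ in which all three forms vary.
\end{abstract}

\maketitle

\section{Introduction}

Let $\mathbb H^3$ be hyperbolic three-space, $\Gamma=\PSL(2,\OO)$ the Picard group and $\mathbb X=\Gamma\backslash\mathbb H^3$. A Hecke--Maass cusp form is a cuspidal joint eigenfunction $f$ of the Laplacian and of all Hecke operators on $\mathbb X$. We write its Laplace eigenvalue as $1+t_f^2$ with $t_f>0$, and we take $f$ real with $\int_{\mathbb X}f^2=1$. Integrals over $\mathbb X$ are taken against the hyperbolic volume.

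Berry's random wave model \cite{Be} predicts that the moments of $f$ become Gaussian as $t_f\to\infty$. In particular the odd moments should tend to zero. Hua, Huang and Li \cite{HHL} conjectured, on the modular surface, that orthogonal forms are moreover statistically independent.

On the modular surface the first four moments of a single cusp form are now understood. The second moment is the quantum unique ergodicity (QUE) theorem of Lindenstrauss \cite{Lin} and Soundararajan \cite{So}. The cubic moment was treated by Watson \cite{Wa} for $\psi=1$ and by Huang \cite{Hu} with a test function $\psi$. Guo \cite{Guo} improved Huang's exponent, treated Eisenstein series, and proved that $\int\psi f^2g\to0$ when $|t_f-t_g|\le t_f^{2/3-\eps}$. For the fourth moment there are Ki's upper bound \cite{Ki} and Zhu's recent asymptotic formula \cite{Zhu}.

In dimension three, Lesesvre, Marchesini and Raulf \cite{LMR} evaluated $\int\psi f^2g$ under the generalized Lindel\"of hypothesis (GLH). To our knowledge it was not known unconditionally that $\int_{\mathbb X}f^3$ tends to zero, or even that it stays bounded.

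Throughout, a \emph{test function} is a fixed function $\psi\in\C+C_c^\infty(\mathbb X)$.

\subsection{The cubic moment of Hecke--Maass cusp forms}

\begin{theorem}\label{thm:cubic}
There is an absolute constant $\delta>0$ such that, for every test function $\psi$ and every Hecke--Maass cusp form $f$ on $\mathbb X$,
\[
\int_{\mathbb X}\psi f^3\ll_\psi t_f^{-\delta}.
\]
\end{theorem}

\begin{remark}
The problem is harder than on a surface. On the modular surface $|\int f^3|^2$ is essentially $t_f^{-2}L(1/2,f\times f\times f)$, and the conductor is $t_f^8$. Any subconvex bound therefore suffices. On $\mathbb X$ the factor is $t_f^{-3}$ and the conductor is $t_f^{16}$. Convexity gives only $\int f^3\ll t_f^{1/2+\eps}$, and to obtain decay one has to lower the exponent of the conductor from $1/4$ to less than $3/16$.

The threshold has a geometric meaning. The spherical wave $\sin(tr)/\sinh r$ on $\mathbb H^3$ is locally bounded in $L^2$, and the integral of its cube over the unit ball tends to $\pi^2$. So Theorem \ref{thm:cubic} cannot follow from local analysis alone.
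\end{remark}

\subsection{The joint cubic moment of Hecke--Maass cusp forms}
Theorem \ref{thm:cubic} is the diagonal case of our main result, in which the forms may or may not be distinct.

\begin{theorem}\label{thm:joint}
There is an absolute constant $\delta>0$ with the following property. Let $f_1,f_2,f_3$ be Hecke--Maass cusp forms on $\mathbb X$ with spectral parameters $t_1\ge t_2\ge t_3$. Then for every test function $\psi$ and every $\eps>0$,
\[
\int_{\mathbb X}\psi f_1f_2f_3\ll_{\psi,\eps}t_2^{\eps}\,t_3^{-\delta}.
\]
\end{theorem}

In particular $\int_{\mathbb X}\psi f^2g\to0$ as $t_f\to\infty$ whenever $t_g\ge t_f^\eta$ for a fixed $\eta>0$. In this range the vanishing obtained in \cite{LMR} thus holds on $\mathbb X$ without GLH.

\begin{remark}
Our $\delta$ is very small and we have not computed it, whereas GLH gives $t_f^{-3/2+\eps}$ in Theorem \ref{thm:cubic}. We obtain no decay when $t_3=t_2^{o(1)}$, which is the QUE range. We treat only the Picard group, and we use the facts that it has one cusp and no exceptional eigenvalues.
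\end{remark}

\subsection{Triple product $L$-functions}
A form is \emph{even} if it is invariant under $\PGL(2,\OO)$.

\begin{corollary}\label{cor:L}
Let $f_1,f_2,f_3$ be even Hecke--Maass cusp forms with $t_3\le t_2\le t_1\le t_2+t_3+1$. With $\delta$ as in Theorem \ref{thm:joint},
\[
L(1/2,f_1\times f_2\times f_3)\ll_\eps t_1^{2+\eps}\,t_3^{1-2\delta}.
\]
\end{corollary}

The analytic conductor $Q$ satisfies $Q^{1/4}\asymp t_1^2t_3(2+t_2+t_3-t_1)$. The bound is therefore subconvex as soon as $t_3\ge t_1^\eta$, even when the conductor drops at $t_1=t_2+t_3$. When $t_2+t_3-t_1\gg t_1$ it reads $Q^{3/16-\delta/8+\eps}$. For triple products with two fixed factors see \cite{BR,Ve,BJN}, and for hybrid bounds obtained by amplification see \cite{HMN}.

\subsection{The main estimate}
We write each form as a superposition of wave packets, which are microlocal lifts to the frame bundle $X=\Gamma\backslash\PSL(2,\C)$. The arithmetic in the proof is contained in the next proposition. Wave packets, and the operator $\omega_r$ which averages over balls of radius $r$, are defined in \S\ref{sec:2}.

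\begin{proposition}\label{prop:mass}
There is an absolute constant $0<\delta_0<1$ such that, for every wave packet $u$ of a Hecke--Maass cusp form with spectral parameter $t$ and all $0<r\ll1$,
\begin{equation}\label{eq:mass}
\big\|\omega_r|u|^2\big\|_{3}\ll t^\eps r^{-4/3},\qquad
\big\|\omega_r|u|^2\big\|_{2}\ll t^\eps r^{-1+\delta_0}.
\end{equation}
\end{proposition}

A spherical wave attains the second bound with $\delta_0=0$, so the content is that $\delta_0>0$. The first bound comes from moments of Fourier coefficients, in the spirit of \cite{Ki}. For the second we show that $W=\omega_r|u|^2$ satisfies $\int W^{3/2}\ll\|\mathcal AW\|_2$ for a Hecke amplifier $\mathcal A$, and we estimate the right side spectrally. The amplifier is that of Iwaniec and Sarnak \cite{IS}. Its use against concentration of mass goes back to Bourgain and Lindenstrauss \cite{BL}, and we control its large eigenvalues by Linnik's device as in \cite{DK}.

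The analytic part uses localized vectors as in the orbit method \cite{NV}, an overlap estimate for tubes of C\'ordoba's type \cite{Co}, and the Cauchy--Schwarz inequality along the stabilizer of one factor. For the last idea compare \cite{Ve} and \cite{CLTT}.

\medskip
\textbf{Structure of this paper.}
In \S\ref{sec:2} we introduce wave packets and collect results on $L$-functions. In \S\ref{sec:3} we bound the spectral components of $|u|^2$ and deduce Corollary \ref{cor:L} from Theorem \ref{thm:joint}. Proposition \ref{prop:mass} is proved in \S\ref{sec:4}, and in \S\ref{sec:5} it is turned into estimates for two wave packets meeting at an angle. Theorem \ref{thm:joint} is proved in \S\ref{sec:6} for small angles and in \S\ref{sec:7} for large angles.

\section{\label{sec:2}Preliminaries}

The letter $\eps$ denotes an arbitrarily small positive number, on which implied constants may depend. The letters $C$ and $c$ denote large and small positive absolute constants. All three may change from line to line.

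\subsection{Automorphic forms}
Let $G=\PGL(2,\C)=\PSL(2,\C)$ and $K=\operatorname{PU}(2)$, with probability Haar measure on $K$. Put $X=\Gamma\backslash G$ and $X'=\PGL(2,\OO)\backslash G$, and
\[
n(w)=\begin{pmatrix}1&w\\0&1\end{pmatrix},\qquad a(y)=\begin{pmatrix}y&0\\0&1\end{pmatrix},\qquad s(z)=a(e^z).
\]
With $\mathrm d^\times y=|y|^{-2}\mathrm dy$ on $\C^\times$, Haar measure in the coordinates $n(w)a(y)k$ is a multiple of $|y|^{-2}\dd w\dd^\times y\dd k$.

For a function $h$ on $X$ we write $(gh)(x)=h(xg)$, and $\mu h=\int gh\dd\mu(g)$ for a measure $\mu$ on $G$. Products of measures are convolutions. Let $B_r$ be the ball of radius $r$ about the identity for a Riemannian metric that is left $G$-invariant and right $K$-invariant. We use two families of probability measures.
\begin{itemize}
\item For $0<r\ll1$, $\omega_r$ is a smooth density, invariant under inversion and under conjugation by $K$. It satisfies $1_{B_r}\ll r^6\omega_r\ll1_{B_{2r}}$, and its derivatives of order $j$ are $O(r^{-6-j})$.
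\item For $0<\ell\le\ell_0:=1/100$, $\mu_\ell$ is the image of $\ell^{-2}b_0(z/\ell)\dd z$ under $s$. Here $b_0$ is a fixed smooth radial probability density, supported in $|z|\le1$ and positive on $|z|\le1/2$.
\end{itemize}

For nonzero $n\in\OO$ let $T_nh(x)=|n|^{-1}\sum_\gamma h(\gamma x)$, where $\gamma$ runs over the integral matrices of determinant $n$ modulo $\SL(2,\OO)$. These operators are self-adjoint and commute with right translations. Their eigenvalues satisfy $\lambda(p)^2=\lambda(p^2)+1$ at primes $p$.

A Hecke--Maass cusp form $f$ with parameter $t$ generates a representation $\pi$ of $G$, which we realize on $L^2(\C)$ by
\[
(\pi(g^{-1})v)(w)=|g'(w)|^{1-it}v(gw).
\]
Let $v\mapsto\Phi_v$ be the isometric embedding into $L^2(X)$. The form $f$ corresponds to a unit vector $v_0$ proportional to $(1+|w|^2)^{-1+it}$. Since $\lambda_f(i)=\pm1$, the function $|\Phi_v|$ lives on $X'$. For either sign, $f$ belongs to a cuspidal representation of $\GL(2)$ over $\mathbb Q(i)$ which is unramified at all finite places. (If $\lambda_f(i)=-1$, multiply $\Phi_v(g)$ by $(\det g/|\det g|)^2$.)

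For smooth $v$ we have the Fourier expansion
\begin{equation}\label{eq:fourier}
\Phi_v(g)=c_f\sum_{n\ne0}\frac{\lambda_f(n)}{|n|}\Wh_v(a(n)g),\qquad |c_f|^2\asymp L(1,\ad f)^{-1}.
\end{equation}
Here $\Wh_v(g)=\Wh_{\pi(g)v}(1)$ and $\Wh_v(a(y))=|y|^{1+it}\hat v(y)$, where $\hat v$ is the Fourier transform for the pairing $e^{-2\pi i\Re(wy)}$. In particular
\begin{equation}\label{eq:kirillov}
\int|\Wh_v(a(y)g)|^2\dd^\times y=\|v\|^2\qquad(g\in G).
\end{equation}

\subsection{Wave packets}
Identify $\mathfrak g=\mathfrak{sl}_2(\C)$ with $\C^3$ so that $\Ad G$ preserves the bilinear product $Y\cdot Y'$, the group $K$ acts through $\operatorname{SO}(3)$, and $\operatorname{diag}(1/2,-1/2)$ is a real unit vector $e$. We write $|Y|$ for the Hermitian norm.

Let $t$ be large and $\rho=t^{1/2}$. A \emph{wave packet} of $f$ is a function
\[
u=\Phi_v,\qquad v(w)=\rho\,\varphi(\rho w),
\]
where $\varphi$ lies in a bounded subset of $C_c^\infty(\C)$ that does not depend on $f$. This set will be enlarged a bounded number of times without comment. Note that $\|u\|_2\ll1$. For $k\in K$, $U=ku$ and $Y\in\mathfrak g$ we define
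\[
D_YU=YU-it\Re(Y\cdot ke)\,U .
\]

\begin{lemma}\label{lem:packet}
Let $u$ be a wave packet of $f$.
\begin{enumerate}
\item[(i)] $D_Y(ku)=(|Y|+\rho|Y\times ke|)\,ku'$ for some wave packet $u'$.
\item[(ii)] If $g\in B_{C/\rho}$, then $gu$ is a wave packet.
\item[(iii)] There are $O(1)$ wave packets $u_j$ such that $h=\sum|u_j|^2$ satisfies $|u|^2\ll\omega_{1/\rho}h$ and $|u|^2\ll\mu_{\ell_0}h$. Moreover $u^*(x)=\sup_{|z|\le\ell_0}|u(xs(z))|$ satisfies $\|u^*\|_2\ll1$.
\item[(iv)] For a suitable choice of $u$ we have $f=\rho\int_Kku\dd k$.
\end{enumerate}
\end{lemma}

\begin{proof}
In (i) we may take $k=1$. Let $Y=\left(\begin{smallmatrix}z/2&p\\q&-z/2\end{smallmatrix}\right)$, so that $z=Y\cdot e$ and $|p|+|q|\asymp|Y\times e|$. With $V=p+zw-qw^2$,
\[
\mathrm d\pi(Y)-it\Re z=-V\partial_w-\bar V\partial_{\bar w}-\Re z+2(1-it)\Re(qw).
\]
On the support of $v$ we have $w\ll1/\rho$, and each derivative costs $\rho$. This gives (i). Part (ii) holds because $t\log|g'(w)/g'(0)|$ and $\rho\,gw$, as functions of $\rho w$, are bounded with all their derivatives on bounded sets.

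For two wave packets $Y(u\bar u')=(D_Yu)\bar u'+u\overline{D_Yu'}$. So the derivatives of $|u|^2$ of order $j\le7$ are $O(\rho^jh)$ for a suitable $h$, and those along $s(z)$ are $O(h)$. Sobolev's inequality on $B_{1/\rho}$, and on a disc in the variable $z$, gives (iii).

For (iv) take $\varphi\ge0$ nonzero and supported in the unit disc. Then $0\le t\log(1+|w|^2)\le1$ on the support of $v$, so $|\langle v,v_0\rangle|\asymp1/\rho$. Now use $\int_K\pi(k)v\dd k=\langle v,v_0\rangle v_0$ and multiply $\varphi$ by a bounded constant.
\end{proof}

\subsection{$L$-functions}
All $L$-functions are over $\mathbb Q(i)$ and are taken without archimedean factors. Let $\sigma$ run over the cuspidal automorphic representations occurring in $L^2(X')$. Since $\Gamma$ has no exceptional eigenvalues \cite[Chapter 7, Proposition 6.2]{EGM}, each $\sigma_\infty$ is induced from a unitary character $\chi(y)=|y|^{i\xi}(y/|y|)^m$. We put $\nu_\sigma=\nu_\chi=1+|\xi|+|m|$.

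If $4\mid m$, then $\chi$ is also a Hecke character. It gives an Eisenstein representation $\sigma_\chi=\chi\boxplus\bar\chi$, for which
\[
L(1/2,\sigma_\chi)=|L(1/2,\chi)|^2,\qquad L(1/2,\ad f\times\sigma_\chi)=|L(1/2,\ad f\otimes\chi)|^2 .
\]

The field $\mathbb Q(i)$ has no nontrivial unramified abelian extension. Hence the lifts $\ad f$, $\ad\sigma$ and $\sym^3f$ of \cite{GJ,KS} are cuspidal, and $\sigma\mapsto\ad\sigma$ is injective \cite[Theorem 4.1.2]{Ra}. We use the following known estimates.
\begin{itemize}
\item $L(1,\ad f)=t^{o(1)}$, $L(1,\ad\sigma)=\nu_\sigma^{o(1)}$ and $L(1,\chi^2)^{-1}\ll\nu_\chi^\eps$; see \cite{HL,Li,MV} and \cite[Chapter 5]{IK}.
\item Rankin--Selberg $L$-functions satisfy the convexity bound, and at $1+\eps$ they are bounded by an arbitrarily small power of the conductor \cite[Theorem 2]{Li}.
\item The $L$-functions of $\GL(1)$ and $\GL(2)$ satisfy a subconvex bound in the analytic conductor \cite[Theorem 1.1]{MV}.
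\end{itemize}
For cuspidal or Eisenstein $\sigma$ with $\nu_\sigma\le t$, the conductors of $\sigma$ and $\ad f\times\sigma$ are $O(\nu_\sigma^4)$ and $O(t^8\nu_\sigma^4)$. So for an absolute $0<\kappa<1$,
\begin{equation}\label{eq:Lbounds}
L(1/2,\sigma)\ll\nu_\sigma^{1-\kappa},\qquad L(1/2,\ad f\times\sigma)\ll t^{2+\eps}\nu_\sigma .
\end{equation}

We also need
\begin{equation}\label{eq:sixth}
\sum_{n\neq0}|\lambda_f(n)|^6|n|^{-2-2\eps}\ll t^\eps .
\end{equation}
Indeed, let $\alpha$ be the larger absolute value of the Satake parameters at $p$. Then $|\lambda_f(p^j)|\le(j+1)\alpha^j$ and $\alpha^6\ll1+|\lambda_f(p^3)|^2$, while $\alpha\le|p|^{7/32}$ by \cite{BB}. The Euler factor of the sum is thus $1+O(\alpha^6|p|^{-2-2\eps})$. So the sum is bounded by a fixed power of $\zeta_{\mathbb Q(i)}(1+\eps)L(1+\eps,\sym^3f\times\overline{\sym^3f})$.

\subsection{Large sieve inequalities}
Let $\mathrm d\chi$ be Lebesgue measure in $\xi$ times counting measure in $m\in4\mathbb Z$.

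\begin{lemma}\label{lem:GL1}
For $1\le Z\le t$ we have $\int_{\nu_\chi\le Z}|L(1/2,\ad f\otimes\chi)|^2\dd\chi\ll t^{2+\eps}Z$.
\end{lemma}

\begin{proof}
The conductor is $O(t^4Z^2)$. By the approximate functional equation \cite[\S5.2]{IK} and Mellin inversion, it suffices to bound the mean square of $\sum b(n)\chi(n)$. The sum runs over ideals $(n)$ of norm at most $N=t^{2+\eps}Z$, and $|b(n)|\le|\lambda_{\ad f}(n)|/|n|$, so that $\sum|b(n)|^2\ll t^\eps$. The points $(\log|n|,\arg n)\in\mathbb R\times\mathbb R/\frac\pi2\mathbb Z$ are $\gg N^{-1/2}$ apart. The classical large sieve therefore gives $O((Z^2+N)t^\eps)$.
\end{proof}

\begin{lemma}\label{lem:linnik}
There is an absolute integer $k_0\ge2$ with the following property. Let $P\ge2$ and $j\in\{1,2\}$, and let $\mathcal P$ be a set of $\gg P/\log P$ non-associate primes with norm in $[P,2P]$. Put $A_\sigma=|\mathcal P|^{-1}\sum_{p\in\mathcal P}\lambda_\sigma(p^j)$. Then
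\[
\sum_{\sigma\ \mathrm{cuspidal},\ \nu_\sigma\le P^4}|A_\sigma|^{2k_0}\ll P^\eps .
\]
\end{lemma}

\begin{proof}
Let $\Pi=\sigma$ if $j=1$ and $\Pi=\ad\sigma$ if $j=2$, so that $\lambda_\sigma(p^j)=\lambda_\Pi(p)$. These $\Pi$ are distinct, cuspidal, unramified at all finite places, and of conductor $P^{O(1)}$. By Thorner and Zaman \cite[Theorem 1.1]{TZ},
\[
\sum_\Pi\Big|\sum_{|n|^2\le N}b(n)\lambda_\Pi(n)\Big|^2\ll(NP)^\eps(N+P^{C})\sum_n|b(n)|^2
\]
for any function $b$ on ideals. Fix $k_0\ge C$.

Each power $\lambda_\Pi(p)^l$ is a linear combination of the $\lambda_\Pi(p^{l'})$ with $l'\le l$, with coefficients independent of $\Pi$ and $p$. Hence $(|\mathcal P|A_\sigma)^{k_0}=\sum b(n)\lambda_\Pi(n)$ with $N=(2P)^{k_0}$. If a tuple of primes contributes to $b(n)$, then each of its primes that does not divide $n$ occurs at least twice. So $b(n)\ll|\mathcal P|^{(k_0-l)/2}$ when $n$ has $l$ distinct prime factors. It follows that $\sum|b(n)|^2\ll|\mathcal P|^{k_0}$, which proves the lemma.
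\end{proof}

\section{\label{sec:3}Triple product formulas and Plancherel formula}

\subsection{The Plancherel formula}
Realize $\sigma_\infty$ on functions with $\phi(n(w)a(y)k)=\chi(y)|y|\phi(k)$, normed in $L^2(K)$. Let $E_\phi$ be the image of $\phi$ under the isometric embedding if $\sigma$ is cuspidal, and its Eisenstein series if $\sigma=\sigma_\chi$. For a rapidly decreasing function $W$ on $X'$ put $\|W\|_\sigma=\sup_{\|\phi\|=1}|\langle W,E_\phi\rangle|$. Then (see \cite[\S2.2]{MV})
\begin{equation}\label{eq:plancherel}
\|W\|_2^2\asymp|\langle W,1\rangle|^2+\sum_{\sigma\ \mathrm{cuspidal}}\|W\|_\sigma^2+\int\|W\|_{\sigma_\chi}^2\dd\chi .
\end{equation}
A Casimir operator acts on $\sigma_\infty$ by a scalar of size $\asymp\nu_\sigma^2$ when $\nu_\sigma$ is large. Applying it repeatedly to $\omega_r$ gives
\begin{equation}\label{eq:cutoff}
\|\omega_rW\|_\sigma\ll_A(1+r\nu_\sigma)^{-A}\|W\|_\sigma\qquad(A\ge0).
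\end{equation}

\subsection{Rankin--Selberg theory and Ichino's formula}
For cuspidal or Eisenstein $\sigma$ we have
\begin{multline}\label{eq:ichino}
\Big|\int_{X'}|\Phi_v|^2E_\phi\Big|^2\ll(t\nu_\sigma)^\eps\,|L(1/2,\sigma)L(1/2,\ad f\times\sigma)|\\
\times\Big|\int_K\phi(k)\int|\Wh_v(a(y)k)|^2\chi(y)|y|^{-1}\dd^\times y\dd k\Big|^2 .
\end{multline}
For Eisenstein $\sigma$ this follows by unfolding and \eqref{eq:fourier}. For cuspidal $\sigma$ it is Ichino's formula \cite{Ic}, with the archimedean integral of matrix coefficients rewritten by \cite[Lemma 3.4.2]{MV}. In both cases the $L$-values at $1$ have been absorbed into $(t\nu_\sigma)^\eps$.

For three even Hecke--Maass forms Ichino's formula reads (see \cite{LMR})
\[
\Big|\int_{\mathbb X}f_1f_2f_3\Big|^2\asymp\frac{L(1/2,f_1\times f_2\times f_3)}{\prod_jL(1,\ad f_j)}\cdot\frac{\prod_{\pm,\pm}\big|\Gamma\big(\frac{1+it_1\pm it_2\pm it_3}2\big)\big|^2}{\prod_j|\Gamma(1+it_j)|^2}.
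\]
In the range of Corollary \ref{cor:L}, Stirling's formula shows that the last quotient is $\asymp(t_1t_2t_3)^{-1}$. So the corollary follows from Theorem \ref{thm:joint} with $\psi=1$.

\subsection{The archimedean integral}
For $0\le\beta<2$ put
\[
I_\beta(v,k)=\int|\Wh_v(a(y)k)|^2|y|^{-\beta}\dd^\times y .
\]

\begin{lemma}\label{lem:local}
Fix $1<\beta<2$. For every smooth vector $v$ we have $\int_KI_\beta(v,k)\dd k\ll t^{-\beta}\|v\|^2$. If $\Phi_v$ is a wave packet, then $\int_KI_1(v,k)^2\dd k\ll t^{-2+\eps}$.
\end{lemma}

\begin{proof}
Write $v=(1+|w|^2)^{-1+it}\tilde v$. Then $K$ acts on $\tilde v$ by rotations of the Riemann sphere, and $\|v\|$ is the $L^2$-norm of $\tilde v$ for the measure $\mathrm d\varsigma=(1+|w|^2)^{-2}\mathrm dw$. Let
\[
d(w,w')=|w-w'|(1+|w|^2)^{-1/2}(1+|w'|^2)^{-1/2}
\]
be the chordal distance. The Fourier transform of $|y|^{-\beta}$ is $c_\beta|w|^{\beta-2}$. Hence, with $o=k^{-1}\infty$,
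\begin{equation}\label{eq:riesz}
I_\beta(v,k)=c_\beta\iint\frac{\tilde v(w)\overline{\tilde v(w')}\,d(w,w')^{\beta-2}}{d(w,o)^{\beta+2it}\,d(w',o)^{\beta-2it}}\dd\varsigma(w)\dd\varsigma(w').
\end{equation}
The integral converges absolutely and is $O(\|\tilde v\|_\infty^2)$.

To average over $k$ is to average over $o$. Put $d=d(w,w')$ and split the $o$-integral smoothly into dyadic regions $\min(d(w,o),d(w',o))\asymp\eta$. On such a region put $q=d/(d+\eta)$. The phase $\log(d(w,o)/d(w',o))$ equals $\log|(o-w)/(o-w')|$ plus a constant. Its gradient has size $\asymp q/\eta$ and its derivatives of order $j$ are $O(q\eta^{-j})$. The derivatives of order $j$ of the amplitude are $O(\eta^{-\beta-j}(d+\eta)^{-\beta})$. By partial integration the region contributes
\[
\ll\eta^{2-\beta}(d+\eta)^{-\beta}(1+tq)^{-3}.
\]
By Schur's test, the norm of the averaged quadratic form is bounded by the following sum over dyadic $\eta,d\le1$:
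\[
\sum_\eta\eta^{2-\beta}\sum_dq^\beta(1+tq)^{-3}\ll\sum_\eta\eta^{2-\beta}\big(t^{-\beta}+t^{-3}\log(2/\eta)\big)\ll t^{-\beta}.
\]
This proves the first claim.

For a wave packet \eqref{eq:riesz} gives $I_\beta\ll t$, and $I_0\ll1$ by \eqref{eq:kirillov}. H\"older's inequality gives $I_1^2\ll I_\beta^{2/\beta}\ll t^{2/\beta-1}I_\beta$. Take $\beta$ close to $2$.
\end{proof}

Apply the Cauchy--Schwarz inequality to the $k$-integral in \eqref{eq:ichino} and use Lemma \ref{lem:local}. For every wave packet $u$ we obtain
\begin{equation}\label{eq:component}
\big\||u|^2\big\|_\sigma^2\ll(t\nu_\sigma)^\eps\,t^{-2}\,|L(1/2,\sigma)L(1/2,\ad f\times\sigma)| .
\end{equation}

\section{\label{sec:4}The proof of Proposition \ref{prop:mass}}

By Lemma \ref{lem:packet}(iii), the bounds for $r<1/\rho$ follow from those for $r=1/\rho$. For $1\le r\ll1$ they follow from those for $r=1$, since $\omega_r$ is dominated by $O(1)$ translates of $\omega_1$. So we assume $1\le H:=1/r\le t^{1/2}$. Let $u=\Phi_v$ and
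\[
W_r=\omega_r|u|^2,\qquad V_r=\omega_r|\Wh_v|^2 .
\]
For $g\in B_r$ we have $W_r(x)\ll W_{3r}(xg)$, and likewise for $V_r$.

\subsection{The $L^3$ bound}
The set of $x=n(w)a(y)k$ with $w\in\C/\OO$ and $|y|\ge1/2$ covers $X$. Put
\[
\Sigma_j(y,k)=\sum_{n\ne0}\frac{|\lambda_f(n)|^{2j}}{|n|^2}V_{3r}(a(ny)k).
\]
By \eqref{eq:fourier}, the integral of $W_{3r}(x)$ over $w$ is $O(t^\eps\Sigma_1)$. For $|w'|\le cr|y|$ we have $n(w')x\in xB_r$, and so $W_r(x)\ll t^\eps(1+H/|y|)^2\Sigma_1$. Together with H\"older's inequality this gives
\begin{equation}\label{eq:horo}
\int W_r(x)^3\dd w\ll t^\eps(1+H/|y|)^4\,\Sigma_1^3\le t^\eps(1+H/|y|)^4\,\Sigma_0^2\,\Sigma_3 .
\end{equation}

To bound $\Sigma_0$ we use
\[
V_{3r}(a(ny)k)\ll H^2\int_{|y'/ny-1|\le cr}V_{9r}(a(y')k)\dd^\times y' .
\]
A given $y'$ occurs for $O(1+r^2|y'/y|^2)$ values of $n$. For these $|n|\asymp|y'/y|$ and $|y'|\ge1/4$. Hence by \eqref{eq:kirillov},
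\[
\Sigma_0\ll1+H^2|y|^2S(k),\qquad S(k)=\int_{|y'|\ge1/4}V_{9r}(a(y')k)|y'|^{-2}\dd^\times y' .
\]
We have $S(k)\ll1$. Lemma \ref{lem:local}, applied to the translates of $v$ with $\beta$ close to $2$, gives
\[
\int_KS(k)^2\dd k\ll\int_KS(k)\dd k\ll t^{-2+\eps}.
\]

For $\Sigma_3$, note that $\|\mathrm d\pi(Y)v\|\ll t|Y|$, and that differentiation along $n(w)$ multiplies $\Wh_v(a(y)g)$ by a linear form in $y$. Thus $\int V_{3r}(a(y)k)|y|^2\dd^\times y\ll t^2$. With \eqref{eq:kirillov} and \eqref{eq:sixth} we get, uniformly in $k$,
\[
\int_{|y|\ge1/2}\Sigma_3\dd^\times y\ll\sum_n\frac{|\lambda_f(n)|^6}{|n|^2}\min\Big(1,\frac{t^2}{|n|^2}\Big)\ll t^\eps,\qquad\int|y|^2\Sigma_3\dd^\times y\ll t^{2+\eps}.
\]
Finally, for $|y|\ge1/2$,
\[
|y|^{-2}(1+H/|y|)^4\Sigma_0^2\ll H^4+H^4|y|^2S(k)^2+H^8S(k)^2 .
\]
Integrating \eqref{eq:horo} against $|y|^{-2}\dd^\times y\dd k$ we obtain
\begin{equation}\label{eq:L3}
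\int_XW_r^3\ll t^\eps(H^4+H^8t^{-2})\ll t^\eps H^4 .
\end{equation}
This is the first bound in \eqref{eq:mass}. Since $\int W_r\ll1$, it implies
\begin{equation}\label{eq:L2weak}
\|W_r\|_2^2\ll t^\eps H^2 .
\end{equation}
By Lemma \ref{lem:packet}(iii) we also have $\||u|^2\|_2^2\ll t^{1+\eps}$.

\subsection{The $L^2$ bound}
Fix a small $\eps_1>0$. If $H\le t^{\eps_1}$ then \eqref{eq:L2weak} is enough, so let $H>t^{\eps_1}$. Put $P=H^{1/2}$.

For each prime, one of $|\lambda_f(p)|$ and $|\lambda_f(p^2)|$ is at least $1/2$. So we can choose $j$ and $\mathcal P$ as in Lemma \ref{lem:linnik} with $|\lambda_f(p^j)|\ge1/2$ for all $p\in\mathcal P$. Let
\[
\mathcal A=|\mathcal P|^{-1}\sum_{p\in\mathcal P}T_{p^j}.
\]
The number $W_r(x)^{1/2}$ is the norm of $g\mapsto u(xg)$ in $L^2(\omega_r)$. Since $T_nu=\lambda_f(n)u$, Minkowski's inequality gives $|\lambda_f(n)|W_r^{1/2}\le T_n(W_r^{1/2})$ pointwise. Hence $W_r^{1/2}\le2\mathcal A(W_r^{1/2})$, and
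\begin{equation}\label{eq:amplify}
\int W_r^{3/2}\le2\langle\mathcal A(W_r^{1/2}),W_r\rangle=2\langle W_r^{1/2},\mathcal AW_r\rangle\ll\|\mathcal AW_r\|_2 .
\end{equation}

We expand $\|\mathcal AW_r\|_2^2$ by \eqref{eq:plancherel}. The operator $\mathcal A$ has norm $O(P)$, so the constant function contributes $O(H)$. By \eqref{eq:cutoff} the spectrum with $\nu_\sigma>Z:=Ht^{\eps_1}$ is negligible. Note that $Z\le\min(t,P^4)$.

On the Eisenstein spectrum the eigenvalues of $\mathcal A$ are at most $3$ in absolute value. By \eqref{eq:component}, the first bound in \eqref{eq:Lbounds} and Lemma \ref{lem:GL1}, this part contributes
\[
\ll t^{-2+\eps}Z^{1-\kappa}\cdot t^2Z=t^\eps Z^{2-\kappa}.
\]

For cuspidal $\sigma$ with $\nu_\sigma\le Z$, \eqref{eq:component} and \eqref{eq:Lbounds} give $\|W_r\|_\sigma^2\ll t^\eps Z^{2-\kappa}$. By H\"older's inequality, Lemma \ref{lem:linnik} and \eqref{eq:L2weak},
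\begin{align*}
\sum_{\nu_\sigma\le Z}|A_\sigma|^2\|W_r\|_\sigma^2
&\le\Big(\max_{\nu_\sigma\le Z}\|W_r\|_\sigma^2\sum_{\nu_\sigma\le Z}|A_\sigma|^{2k_0}\Big)^{1/k_0}\Big(\sum_\sigma\|W_r\|_\sigma^2\Big)^{1-1/k_0}\\
&\ll t^\eps Z^{2-\kappa/k_0}.
\end{align*}
Thus \eqref{eq:amplify} gives $\int W_r^{3/2}\ll t^{\eps+\eps_1}H^{1-\kappa/(2k_0)}$. Combining this with \eqref{eq:L3},
\[
\int W_r^2\le\Big(\int W_r^{3/2}\Big)^{2/3}\Big(\int W_r^3\Big)^{1/3}\ll t^{\eps+\eps_1}H^{2-\kappa/(3k_0)} .
\]
As $\eps_1$ is arbitrary, Proposition \ref{prop:mass} holds with $\delta_0=\kappa/(6k_0)$. \qed

\section{\label{sec:5}Averages over two tori}

Let $T$ be large. We call $h\in L^2(X)$ \emph{admissible} if
\[
\big\|\omega_r|h|\big\|_2\ll T^\eps r^{-1+\delta_0}\qquad\text{for all }0<r\ll1 .
\]
This property is preserved by pointwise domination, by bounded translations and by averaging. By Proposition \ref{prop:mass}, $|u|^2$ is admissible if $u$ is a wave packet of a form with parameter at most $T$.

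Let $0<\vartheta\le1$. We say that $g=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)\in\SL(2,\C)$ \emph{has angle} $\vartheta$ if its entries are at most $2$ in absolute value and $|ab|\asymp|cd|\asymp\vartheta$. For $k\in K$ one has $2|ab|=2|cd|=|e\times ke|$. If $k\in K$ has angle $\vartheta$, then so does every element at distance $o(\vartheta)$ from $k$.

\begin{lemma}\label{lem:tori}
Let $h$ be admissible and let $g$ have angle $\vartheta$. Then
\begin{equation}\label{eq:tori1}
\|\mu_{\ell_0}g^{-1}\mu_{\ell_0}h\|_2\ll T^\eps\vartheta^{-1+\delta_0}.
\end{equation}
There are absolute constants $C_1\ge1$ and $0<c_1<1$ such that, for $0<\ell\le\ell_0$ and $0<r\le1$,
\begin{equation}\label{eq:tori2}
\|\mu_\ell g^{-1}\mu_\ell(h-\omega_rh)\|_2\ll T^\eps(\ell\vartheta)^{-C_1}r^{c_1}.
\end{equation}
\end{lemma}

\begin{proof}
We have $\|\mu_\ell g^{-1}\mu_\ell h\|_2^2=\langle\Lambda h,h\rangle$ with $\Lambda=\mu_\ell\,g\mu_\ell\mu_\ell g^{-1}\mu_\ell$. The measure $\Lambda$ is the image of a smooth density $O(\ell^{-6})$ on $|z_1|,|z_2|\le\ell$, $|z|\le2\ell$ under the map $(z_1,z,z_2)\mapsto s(z_1)gs(z)g^{-1}s(z_2)$. In $\SL(2,\C)$ this product has entries
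\begin{gather*}
g_{11}=e^{(z_1+z_2)/2}\big(\cosh\tfrac z2+(ad+bc)\sinh\tfrac z2\big),\\
g_{12}=-2ab\,e^{(z_1-z_2)/2}\sinh\tfrac z2,\qquad g_{21}=2cd\,e^{(z_2-z_1)/2}\sinh\tfrac z2 .
\end{gather*}
Since $g_{11}$ is close to $1$, these three entries are coordinates on $G$. On $z\ne0$ the map is injective: $g_{12}/g_{21}$ determines $z_1-z_2$, then $g_{12}$ determines $z$, and then $g_{11}$ determines $z_1+z_2$. Its complex Jacobian has size $\asymp\vartheta^2|z|$.

Write $\Lambda=\sum_\eta\Lambda_\eta$ by a smooth dyadic partition $|z|\asymp\eta\ll\ell$. Then $\Lambda_\eta$ has a smooth density $O(\ell^{-6}\vartheta^{-4}\eta^{-2})$, whose first derivatives are $O((\ell\eta\vartheta)^{-C})$. It is supported within $O(\eta\vartheta)$ of $\{s(z):|z|\le1\}$. Put $r'=C\eta\vartheta$. On this support the measure $\int_{|z|\le2}\omega_{r'}s(z)\omega_{r'}\dd z$ has density $\gg(r')^{-4}$. Therefore
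\begin{equation}\label{eq:near}
|\langle\Lambda_\eta h,h\rangle|\ll\ell^{-6}\eta^2\big\|\omega_{r'}|h|\big\|_2^2\ll T^\eps\ell^{-6}\eta^{2\delta_0}\vartheta^{-2+2\delta_0}.
\end{equation}
Summing over $\eta$ with $\ell=\ell_0$ gives \eqref{eq:tori1}.

The function $h'=h-\omega_rh$ is admissible, so \eqref{eq:near} holds for it too. On the other hand $\Lambda_\eta h'=(\Lambda_\eta-\Lambda_\eta\omega_r)h$, and the measure $\Lambda_\eta-\Lambda_\eta\omega_r$ has bounded support and density $O(r(\ell\eta\vartheta)^{-C})$. Dominating it by a multiple of $\omega_C\omega_C$ gives
\[
|\langle\Lambda_\eta h',h'\rangle|\ll T^\eps r(\ell\eta\vartheta)^{-C}.
\]
We use this for $\eta\ge r^{1/(2C)}$ and \eqref{eq:near} for smaller $\eta$, and obtain \eqref{eq:tori2}.
\end{proof}

\begin{lemma}\label{lem:bilinear}
Let $u$ be a wave packet of a form with parameter at most $T$, let $u'$ be a wave packet of any form, and let $g$ have angle $\vartheta$. Then for $M\ge1$,
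\begin{align}
\int_X|u(x)|^2|u'(xg)|\dd x&\ll T^\eps\vartheta^{-1+\delta_0},\label{eq:bil1}\\
\int_X|u(x)|^2\big(|u'(xg)|-M\big)_+\dd x&\ll T^\eps\vartheta^{-C_1}M^{-c_1/8}.\label{eq:bil2}
\end{align}
\end{lemma}

\begin{proof}
By Lemma \ref{lem:packet}(iii), $|u|^2\ll\mu_{\ell_0}h$ with $h=\sum|u_j|^2$ admissible. Also $|u'|\le\mu_{\ell_0}F$, where $F=(u')^*$ has $\|F\|_2\ll1$. The first integral is thus $\ll\langle\mu_{\ell_0}g^{-1}\mu_{\ell_0}h,F\rangle$, and \eqref{eq:tori1} applies.

In the second integral we may replace $F$ by $F1_{F>M}$, whose $L^{3/2}$-norm is $O(M^{-1/3})$. Write $h=\omega_rh+(h-\omega_rh)$. For the first term use the $L^3$ bound in \eqref{eq:mass}, and for the second use \eqref{eq:tori2}. The integral is
\[
\ll T^\eps\big(r^{-4/3}M^{-1/3}+\vartheta^{-C_1}r^{c_1}\big),
\]
and we take $r=M^{-1/8}$.
\end{proof}

\section{\label{sec:6}The proof of Theorem \ref{thm:joint} (small angles)}

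If $t_3$ is bounded, then so is $\|f_3\|_\infty$ and the theorem is trivial. So let $t_3$ be large. Put $T=t_1$ and $\rho_j=t_j^{1/2}$, and choose wave packets $u_j$ of $f_j$ as in Lemma \ref{lem:packet}(iv). Since $\psi$ is right $K$-invariant,
\begin{equation}\label{eq:decomp}
\int_{\mathbb X}\psi f_1f_2f_3=\rho_1\rho_2\rho_3\iint_{K^2}J(k_2,k_3)\dd k_2\dd k_3,\qquad J=\int_X\psi\,U_1U_2U_3 ,
\end{equation}
where $U_j=k_ju_j$ and $k_1=1$. Put
\[
e_j=k_je,\qquad\Xi=t_1e_1+t_2e_2+t_3e_3,\qquad\vartheta=|e_1\times e_3|,\qquad\theta=\vartheta+1/\rho_3 .
\]

\begin{lemma}\label{lem:localize}
We have
\[
\int_{\mathbb X}\psi f_1f_2f_3\ll T^\eps\sup\theta\,|J(k_2,k_3)|+T^{-100},
\]
where the supremum is over the pairs $(k_2,k_3)$ with $\Xi\ll T^\eps\rho_1$.
\end{lemma}

\begin{proof}
Let $Y$ be a real unit vector. The identity $\int Y(\psi U_1U_2U_3)=0$ expresses $-i(Y\cdot\Xi)J$ as a sum of four integrals. In one of them $\psi$ is replaced by $Y\psi$, and in the others one $U_j$ is replaced by $D_YU_j$. We iterate this and use Lemma \ref{lem:packet}(i). An integral of three wave packets against a bounded function is $O(T)$, by H\"older's inequality and the bound following \eqref{eq:L2weak}. So $J\ll T^{-200}$ unless
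\begin{equation}\label{eq:resonance}
|Y\cdot\Xi|\le T^\eps\Big(1+\sum_j\rho_j|Y\times e_j|\Big)\qquad\text{for all real unit vectors }Y.
\end{equation}

Assume \eqref{eq:resonance}. Then $\Xi\ll T^\eps\rho_1$. This forces $t_2\asymp T$. Taking the cross product of $\Xi$ with $e_1$ and with $e_3$ we also get
\begin{equation}\label{eq:angles}
|e_1\times e_2|\ll\frac{t_3\vartheta}T+\frac{T^\eps}{\rho_1},\qquad|e_2\times e_3|=\frac{t_1}{t_2}\vartheta+O\Big(\frac{T^\eps}{\rho_1}\Big).
\end{equation}
Now \eqref{eq:resonance} with $Y=e_2$ gives $e_2\cdot\Xi\ll T^\eps\rho_3\theta$. Hence
\[
|t_1e_1+t_3e_3|^2=|\Xi-t_2e_2|^2=t_2^2+O(T^{1+\eps}\rho_3\theta).
\]
For $\theta$ in a dyadic range, $e_1\cdot e_3$ therefore lies in a fixed interval of length $O(T^\eps\theta/\rho_3)$. This confines $k_3$ to a set of measure $O(T^\eps\theta/\rho_3)$. Given $k_3$, the bound on $\Xi$ confines $k_2$ to a set of measure $O(T^{-1+\eps})$. Since $\rho_1\rho_2\rho_3\le T\rho_3$, the lemma follows from \eqref{eq:decomp}.
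\end{proof}

From now on we fix $(k_2,k_3)$ with $\Xi\ll T^\eps\rho_1$. Then $t_2\asymp T$ and \eqref{eq:angles} holds. It remains to show that $\theta|J|\ll T^\eps t_3^{-\delta}$.

By the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:CS}
|J|^2\ll\int|U_1|^2|U_3|\cdot\int|U_2|^2|U_3| .
\end{equation}
By Lemma \ref{lem:packet}(ii), we may move $k_3$ by $O(1/\rho_3)$ if we change the wave packet $u_3$ accordingly. So for $j=1,2$ we may apply \eqref{eq:bil1} to $\int|U_j|^2|U_3|$ with an angle $\asymp|e_j\times e_3|+1/\rho_3$. By \eqref{eq:angles} this angle is $\gg T^{-\eps}\theta$. We conclude that
\begin{equation}\label{eq:small}
\theta|J|\ll T^\eps\theta^{\delta_0}.
\end{equation}
This is sufficient when $\vartheta\le t_3^{-\gamma}$, for any absolute $\gamma>0$.

\section{\label{sec:7}The proof of Theorem \ref{thm:joint} (large angles)}

With $C_1$ and $c_1$ as in Lemma \ref{lem:tori}, set
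\[
r=t_3^{-1/4},\qquad R=r^{-c_1/(4C_1+1)},\qquad\ell=R^{-3},\qquad M=R^{1/16}.
\]
In view of \eqref{eq:small} we may assume
\begin{equation}\label{eq:large}
\vartheta\ge M^{-c_1/(16C_1)} .
\end{equation}
Then $\vartheta\ge R^{-1/8}$ and $R/\rho_3\le\ell=o(\vartheta)$. By \eqref{eq:angles}, both $k_3$ and $k_2^{-1}k_3$ have angle $\vartheta$.

\subsection{Truncation and averaging}
Let $\tilde U_3=U_3\min(1,M/|U_3|)$ and $\tilde U_2=\psi U_2$, and put $\tilde J=\int U_1\tilde U_2\tilde U_3$. Since $|U_3-\tilde U_3|=(|U_3|-M)_+$, we may argue as in \eqref{eq:CS} and use \eqref{eq:bil2} and \eqref{eq:large}. This gives
\begin{equation}\label{eq:trunc}
J-\tilde J\ll T^\eps M^{-c_1/16}.
\end{equation}

Put $\Psi=\tilde U_2\tilde U_3$, so that $\|\Psi\|_2\ll M$. Lemma \ref{lem:packet}(i) gives $\|s(z)U_1-e^{it_1\Re z}U_1\|_2\ll|z|$. By the invariance of the measure,
\[
\tilde J=e^{it_1\Re z}\int U_1\cdot s(z)\Psi+O(M|z|).
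\]
We average over $|z|\le R/\rho_3$ and apply the Cauchy--Schwarz inequality. After expanding the square, we estimate trivially the differences $z$ with $|z|\le R^{1/2}/\rho_3$. We get
\begin{equation}\label{eq:vdc}
|\tilde J|^2\ll\frac{M^2}R+\sup_{R^{1/2}\le\rho_3|z|\le2R}\Big|\int h_2h_3\Big|,\qquad h_j=\big(s(z)\tilde U_j\big)\overline{\tilde U_j}.
\end{equation}
Fix $z$ in this range. We shall see that $h_j$ varies slowly along the torus $k_js(\C)k_j^{-1}$, while $h_3$ oscillates in another direction. Lemma \ref{lem:tori} then shows that $h_2$ and $h_3$ are almost orthogonal.

\subsection{Derivatives of $h_2$ and $h_3$}
In what follows $W$ stands for an average of functions $|u(xgk_2)|^2$, and $F$ for an average of functions $|u'(xgk_3)|$. Here $u$ and $u'$ are wave packets of $f_2$ and $f_3$, and $g\in B_{C\ell}$. Every such $W$ is admissible, and by \eqref{eq:bil1},
\begin{equation}\label{eq:WF}
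\int W\ll1,\qquad\int WF\ll T^\eps\vartheta^{-1}.
\end{equation}
Clearly $|h_2|\ll W$, $|h_3|\le M^2$ and $|h_3|\le MF$.

We extend the notation $D_Y=Y-it_j\Re(Y\cdot e_j)$ to $\tilde U_j$. Then $D_Y\tilde U_2=(Y\psi)U_2+\psi D_YU_2$. The truncation map is $1$-Lipschitz on $\C$ and commutes with rotations, so $|D_Y\tilde U_3|\le|D_YU_3|$ almost everywhere on each orbit of $Y$. With $Y'=\Ad(s(-z))Y$ we have
\begin{equation}\label{eq:deriv}
Yh_j=it_j\Re\big((Y'-Y)\cdot e_j\big)h_j+\big(s(z)D_{Y'}\tilde U_j\big)\overline{\tilde U_j}+\big(s(z)\tilde U_j\big)\overline{D_Y\tilde U_j}.
\end{equation}
The map $\Ad s(z)$ fixes $e=e_1$, and on the orthogonal complement it is a complex rotation with eigenvalues $e^{\pm z}$. Hence, with $\vartheta_j=|e_1\times e_j|$,
\begin{equation}\label{eq:rot}
|\Ad(s(\pm z))e_j-e_j|\asymp|z|\vartheta_j,\qquad\big(\Ad(s(\pm z))e_j-e_j\big)\cdot e_j=(\cosh z-1)\vartheta_j^2 .
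\end{equation}
By \eqref{eq:angles}, $\rho_j|z|\vartheta_j\ll T^\eps R$ for $j=2,3$.

First let $Y\in\C e_j$ be a unit vector. By \eqref{eq:rot}, the coefficient of $h_j$ in \eqref{eq:deriv} is $O(T^\eps R^2)$, and $\rho_j|Y'\times e_j|\ll T^\eps R$. Lemma \ref{lem:packet}(i) gives $|Yh_2|\ll T^\eps R^2W$ if $j=2$, and $|Yh_3|\ll T^\eps R^2MF$ if $j=3$. With $\mu^{(j)}=k_j\mu_\ell k_j^{-1}$ and $\ell=R^{-3}$ we deduce
\begin{equation}\label{eq:smooth}
|h_2-\mu^{(2)}h_2|\ll T^\eps R^{-1}W,\qquad|h_3-\mu^{(3)}h_3|\ll T^\eps R^{-1}MF .
\end{equation}

Next, for any $Y$ we have $(Y'-Y)\cdot e_3=Y\cdot(\Ad(s(z))e_3-e_3)$. So by \eqref{eq:rot} there is a unit vector $Y\in\C^3$ with
\[
\Theta:=t_3\Re\big((Y'-Y)\cdot e_3\big)\gg t_3|z|\vartheta\ge\rho_3R^{1/2}\vartheta .
\]
For this $Y$, \eqref{eq:deriv} reads $Yh_3=i\Theta h_3+O(\rho_3MF)$. Put $g_0=\exp(\pi Y/\Theta)\in B_{C/\rho_3}$. Integrating along the orbit of $Y$ gives
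\begin{equation}\label{eq:osc}
|h_3+g_0h_3|\ll R^{-1/2}\vartheta^{-1}MF .
\end{equation}

\subsection{Conclusion}
We use \eqref{eq:osc} to replace $2h_3$ by $(1-g_0)h_3$. We then use \eqref{eq:smooth} to replace first $h_2$ and then $h_3$ by their torus averages. The errors are bounded by \eqref{eq:WF}. Since $\vartheta\ge R^{-1/8}$,
\begin{equation}\label{eq:final}
2\int h_2h_3=\int\mu^{(2)}h_2\cdot(1-g_0)\mu^{(3)}h_3+O(T^\eps M^2R^{-1/4}).
\end{equation}
On the right we write $h_2=\omega_rh_2+(h_2-\omega_rh_2)$.

The measure $(1-g_0^{-1})\mu^{(2)}\omega_r$ has total variation $O(1/(r\rho_3))$. So the term $\omega_rh_2$ contributes
\[
\ll\frac{\|h_2\|_1\|h_3\|_\infty}{r\rho_3}\ll M^2t_3^{-1/4}\le M^2R^{-1}.
\]

For the other term let $h=k_2^{-1}h_2$, which is admissible. Let $g_1\in\{1,g_0\}$ and $g=k_2^{-1}g_1k_3$, which has angle $\vartheta$. As $\omega_r$ commutes with $K$,
\[
\int\mu^{(2)}(h_2-\omega_rh_2)\cdot g_1\mu^{(3)}h_3=\int\mu_\ell g^{-1}\mu_\ell(h-\omega_rh)\cdot k_3^{-1}h_3 .
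\]
By \eqref{eq:tori2} and the finiteness of the volume of $X$, this is
\[
\ll T^\eps M^2(\ell\vartheta)^{-C_1}r^{c_1}\le T^\eps M^2R^{4C_1}r^{c_1}=T^\eps M^2R^{-1}.
\]

Thus \eqref{eq:final} gives $\int h_2h_3\ll T^\eps M^2R^{-1/4}$, and \eqref{eq:vdc} gives $\tilde J\ll T^\eps MR^{-1/8}=T^\eps M^{-1}$. Together with \eqref{eq:trunc} this shows
\[
J\ll T^\eps M^{-c_1/16}.
\]
Here $M$ is a fixed positive power of $t_3$. With Lemma \ref{lem:localize} and \eqref{eq:small}, this completes the proof of Theorem \ref{thm:joint}, and hence of Theorem \ref{thm:cubic} and Corollary \ref{cor:L}. \qed

\end{document}
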